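\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\slo}{\operatorname{sl}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bK}{\mathbf{K}}
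\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\hchi}{\widehat{\chi}}
\newcommand{\ep}{\epsilon}

\begin{document}
\title{Manin's Conjecture for Moduli Spaces of Vector Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count torsion-free sheaves of any rank on an arithmetic surface by their discriminant, using wall-crossing and an iterated Poisson summation over extensions. We apply this to the moduli space of stable bundles of coprime rank and degree and fixed determinant on a curve over a number field. Outside an explicit thin set, the number of its rational points of bounded height is asymptotically at most the number predicted by Manin and Peyre. In rank three, and in rank five with degree $\pm2$ modulo $5$, we prove their conjecture in full, with equidistribution. The analytic input is the recent zero-free half-plane for Dedekind zeta functions.
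\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth projective geometrically connected curve of genus $g\ge2$ over a number field $F$, and let $L$ be a line bundle on $C$ whose degree is prime to $r\ge 2$. The moduli space $M$ of stable bundles of rank $r$ and determinant $L$ is a smooth Fano variety of dimension $(r^2-1)(g-1)$. It has Picard number one and index two \cite{DN}, and it is geometrically rational \cite{KS}. An adelic metric on its canonical bundle defines an anticanonical height $H$ on $M(F)$ and a Tamagawa measure $\tau$ on $M(\mathbb A_F)$.

The conjecture of Manin and Peyre \cite{FMT, Pe}, in the form allowing a thin exceptional set (see \cite{LST}), predicts that for some thin set $M^{\rm exc}\subset M(F)$ and every continuous $\phi$ on $M(\mathbb A_F)$,
\begin{equation}\label{manin}
\lim_{B\to\infty}\frac1B\sum_{\substack{E\in M(F)\setminus M^{\rm exc}\\ H(E)\le B}}\phi(E)=\frac12\int\phi\,d\tau .
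\end{equation}
We call a bundle $E$ on $C$ {\em exceptional} if it has a subbundle $0\ne E'\ne E$, defined over $F$, with $\chi(E',E/E')\le0$. We take $M^{\rm exc}$ to be the set of exceptional points.

Heights on $M$ were studied by Gasbarri \cite{Ga}, and the arithmetic Bogomolov inequality by Moriwaki \cite{Mo}. The geometric counterpart of the problem, the space of rational curves on $M$, was described in rank two by Castravet \cite{Ca}. We know of no published asymptotic formula for $M(F)$ with $r\ge3$. Our approach is to extend a rational point to a sheaf on an arithmetic surface and to count such sheaves.

First, we put a measure on these sheaves and use Serre duality to obtain a Poisson formula for their extensions (Proposition~\ref{poisson}). Together with Harder--Narasimhan filtrations, it bounds the number of sheaves, with or without a section, up to a small power of the height.

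Next, we lower the rank one step at a time by the Poisson formula until we reach sums of Dedekind zeta functions. Each step leaves a boundary term. We evaluate only the first of them. The others satisfy first order differential equations which force their sum to be small. This gives a mass formula in every rank (Theorem~\ref{mass}), our first main result.

Finally, we pass from sheaves to rational points. Our second main result (Theorem~\ref{main}) says that {\em \eqref{manin} holds for $r=3$, and for $r=5$ with $\deg L\equiv\pm2\pmod5$, and that for every $r$ and $\phi\ge 0$ the upper limit of the left side is at most the right side.} We do not prove the matching lower bound in the other cases. What is missing is explained at the end of the paper.

Both results depend on the following theorem, proved in the recent preprints \cite[Theorem 1.1]{CT} and \cite[Theorem 17.1]{Li}, which build on \cite{OAI}:
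\begin{equation}\label{QRH}
\zeta_K(w)\ne0\quad\text{for every number field $K$ and }\operatorname{Re}w>31/32 .
\end{equation}
It is used only in Lemma~\ref{bottom}, where any absolute constant less than $1$ would serve in place of $31/32$.

\section{Homological Algebra on an Arithmetic Surface}

In this section we define a measure on sheaves and compute the volume of their extensions.

\subsection{Framed sheaves}
Put $\gamma=g-1$. Let $S$ be a finite set of places, containing the infinite ones, such that the ring $\fo$ of $S$-integers is principal and $C$ extends to a smooth projective curve $\cC$ over $\fo$. Let $\omega$ be its canonical bundle. Put $F_S=\prod_{v\in S}F_v$ and $|\cdot|=\prod_{v\in S}|\cdot|_v$. We use the Haar measure giving $F_S/\fo$ volume one, and a character for which $\fo$ is its own annihilator. Let $\zeta^*$ be the residue at $1$ of the zeta function of $\fo$. At finite places, smooth means locally constant.

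A {\em sheaf} is a nonzero torsion-free coherent sheaf on $\cC$. The generic fiber of a sheaf $\cE$ is denoted by $E$, and its fiber at a prime $\fp\notin S$ by $\cE_\fp$. We write $q$ for the norm of $\fp$, put $\slo E=\deg E/\rk E$, and omit tensor signs.

Fix a large integer $N$. Put $V(E)=H^0(E\omega^N)$ and $p=\chi(E\omega^N)$. For a given rank and degree, let $R$ be the open part of the Quot scheme which parametrizes coherent sheaves $E$ on the fibers of $\cC$, torsion allowed, such that $E\omega^N$ is globally generated and has no $H^1$, together with a basis of $V(E)$. Both $R$ and the locus $R_L$ where $\det E=L$ are smooth over $\fo$. Let $R^b$ be the open part where $|\deg E|\le b$ and all quotients of $E$ have slope at least $-b$.

A {\em frame} of a sheaf $\cE$ is a basis of $V(E)\otimes F_S$. It determines a point $\rho(\cE)\in R(F_S)$. It also determines norms on the spaces $V(E)\otimes F_v$, and these determine the frame up to the standard maximal compact subgroup $\bK\subset GL_p(F_S)$. For $\lambda\in F_S^\times$, let $\cE[\lambda]$ be $\cE$ with its frame multiplied by $\lambda$. The measure $d\cE$ on framed sheaves is the sum, over isomorphism classes of sheaves, of the Haar measure on frames modulo $\mathrm{Aut}\,\cE$. Haar measures on groups are those given by invariant volume forms over $\fo$.

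All our sets of framed sheaves will be {\em bounded}: for some $b$, the points $\rho(\cE)$ lie in a compact subset of $R^b(F_S)$, and $N$ is large in terms of $b$. Saturated subsheaves of degree bounded below, and the corresponding quotients, inherit norms. They again form bounded sets, because relative Quot schemes are proper. We frame $\cE\omega^{\pm1}$ and $\det\cE$ by local trivializations of the vector bundles $V(E\omega^{\pm1})$ and $V(\det E)$ on $R$. Each of these constructions replaces $b$ by a number independent of $N$, and we perform boundedly many of them, so one $N$ serves for a whole argument. In this section, implied constants depend on the bounded sets.

\subsection{The Euler form}
Consider a line bundle on the stack of coherent sheaves on $\cC/\fo$, with a smooth $\bK$-invariant norm on its pullback to $R(F_S)$. Its fiber at a framed sheaf is a free $\fo$-module with a norm, and its {\em degree} is minus the logarithm of the norm of a generator. Isomorphic line bundles with any norms have degrees that differ by a smooth function of $\rho$. We write $\equiv$ for equality modulo such functions, and use the same convention for several sheaves and for filtered sheaves.

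Let $\hchi(\cE,\cG)$ be the degree of $\det\RHom(\cE,\cG)$, and let $2\gamma\,x(\cE)$ be the degree of the Deligne pairing $\langle\det\cE,\omega\rangle$. For $\cE$ of rank $k$, put
\[\Delta(\cE)=-\hchi(\cE,\cE),\qquad y(\cE)=x(\cE)/k,\qquad \nu(\cE)=(\slo E,\,y(\cE),\,j(E)),\]
where $j(E)=[\det E]/k-\slo E\cdot[\omega]/2\gamma\in\mathrm{Jac}(C)(F)\otimes\RR$. We give such triples the quadratic form $(a,y,j)^2=2ay-|j|^2$, where $|j|^2$ is the N\'eron--Tate form. Passing from $\cE$ to $\cE[\lambda]$ fixes $\rho$ and $\Delta$. It adds
\begin{equation}\label{scale}
k\log|\lambda|,\qquad \chi(G,E)\log|\lambda|,\qquad-\chi(E,G)\log|\lambda|
\end{equation}
to $x(\cE)$, $\hchi(\cG,\cE)$, $\hchi(\cE,\cG)$, respectively.

\begin{Prop}\label{RR}
For $\cE,\cG$ of ranks $k,k'$,
\[\frac{\hchi(\cE,\cG)}{kk'}\equiv\frac{(\nu(\cG)-\nu(\cE))^2}{2}-\gamma\,(y(\cG)-y(\cE))-\frac{\Delta(\cE)}{2k^2}-\frac{\Delta(\cG)}{2k'^2}.\]
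\end{Prop}

\begin{proof}
Deligne's Riemann--Roch isomorphism \cite{De} is compatible with base change and exact sequences, so it holds on the stack. Apply it to $\RHom(\cE,\cG)$, $\RHom(\cE,\cE)$ and $\RHom(\cG,\cG)$, and eliminate the second Chern classes. What remains are Deligne pairings of $\det\cE$, $\det\cG$ and $\omega$. On classes of degree zero, the pairing is minus the N\'eron--Tate pairing \cite{Fa, Hr}, for the canonical norm of the Poincar\'e bundle. That norm is smooth on $F_S$-points.
\end{proof}

Let $\cE$ have a filtration with factors $\cG_1,\dots,\cG_l$, where $\cG_1$ is a subsheaf. We use the index $i$ for the invariants of $\cG_i$. Then $x\equiv\sum x_i$ and $\Delta\equiv-\sum_{i,j}\hchi(\cG_i,\cG_j)$. From these two relations alone, Proposition~\ref{RR} gives
\begin{align}
\frac\Delta k&\equiv\sum_i\frac{\Delta_i}{k_i}-\Var,\qquad\text{where }\Var=\sum_ik_i(\nu_i-\nu)^2,\label{var}\\
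-\sum_{i<j}\hchi(\cG_j,\cG_i)&\equiv\frac12\Big(\Delta-\sum_i\Delta_i\Big)+\gamma\sum_{i<j}k_ik_j(y_i-y_j).\label{half}
\end{align}

The canonical bundle of $R_L$ is $\det\RHom(E,E)$, up to a line bundle pulled back from $\fo$. So the norm defining $\Delta$ also defines a measure $d\rho$ on $R_L(F_S)$.

\subsection{Small homomorphisms}
For $f\in\Hom(\cE,\cG)$, let $\|f\|_v$ be its operator norm on $V(E)\otimes F_v$, and put $\|f\|=\prod_v\|f\|_v$. Call $f$ {\em small} if all $\|f\|_v\le1$. Let $h(\cE,\cG)$ be the logarithm of the number of small homomorphisms. We use three standard facts on lattices of bounded rank.
\begin{itemize}
\item If $f_1,f_2,\dots$ realize the successive minima of $\|\cdot\|$ over $F$, then $h=\sum_i(-\log\|f_i\|)^++O(1)$.
\item The number of vectors with all $\|f\|_v\le T$ is at most $(2T)^{O(1)}e^h$ for $T\ge1$.
\item Up to $O(1)$, $h$ is subadditive on short exact sequences in each variable.
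\end{itemize}

\begin{Lemma}\label{eff}
Let $f:\cE\to\cG$ be injective, with both sheaves of rank $k$. Write $\operatorname{div}(\det f)=D+\operatorname{div}Q$ with $D$ horizontal and $Q\in\fo$. Let $6\gamma\operatorname{ht}D\ge0$ be the height of the Chow form of $D$ in the tricanonical embedding. Then
\[\operatorname{ht}D+\log|Q|\le x(\cG)-x(\cE)+k\log\|f\|+O(1).\]
\end{Lemma}

\begin{proof}
For $\sigma\in H^0(\omega^3)$, the symbol $\langle\det f,\sigma\rangle$ lies in a line of degree $6\gamma(x(\cG)-x(\cE))+O(1)$. As a polynomial in $\sigma$, it is $Q^{6\gamma}$ times the Chow form of $D$. It is homogeneous of degree $6\gamma k$ in $f$, so it suffices to see that its norm is bounded for $\|f\|_v\le1$. Take the closure, over $R\times R$, of the scheme of homomorphisms between vector bundles, and normalize it. Over this base, $\det f$ extends across the set of codimension two where the sheaves are not locally free. So the symbol is regular on a finite cover, hence locally bounded.
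\end{proof}

\subsection{Extensions}
Let $\HH$ be the vector bundle over $R\times R$ whose fiber at $(E',E'')$ is $\Hom(K,E')$, where $K=\ker(V(E'')\otimes\omega^{-N}\to E'')$. The complex
\begin{equation}\label{cx}
\Hom(V(E''),V(E'))\longrightarrow\HH
\end{equation}
computes $\RHom(E'',E')$. Thus $\Hom(E',E''\omega)\subset\HH^\vee$, and the norm defining $\hchi(\cE'',\cE')$ gives a Haar measure on the fibers of $\HH$. A point of $\HH$ is an extension $E$ of $E''$ by $E'$ with a splitting of $V(E)\to V(E'')$, so $\HH$ maps to the scheme $R$ for $E$. The preimage of a compact subset of $R^b(F_S)$ is compact, being closed in a relative Quot scheme.

For framed sheaves $\cE',\cE''$, let $\Gamma(\cE'',\cE')$ be the group of extensions $0\to\cE'\to\cE\to\cE''\to0$ with a splitting of $V(E)\otimes F_S\to V(E'')\otimes F_S$. Each element is a framed sheaf. The group is an extension of $\Ext^1(\cE'',\cE')$ by $(\Hom(V(E''),V(E'))\otimes F_S)/\Hom(\cE'',\cE')$, which gives it a Haar measure.

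\begin{Prop}\label{poisson}
\begin{enumerate}
\item For a suitable Haar measure on $\bK$, summing over saturated subsheaves of given rank and degree,
\[\int\sum_{\cE'\subset\cE}\Phi(\cE',\cE)\,d\cE=\iint\int_{\Gamma(\cE'',\cE')}\int_\bK\Phi(\cE',\cE\cdot\mathsf k)\,d\mathsf k\,d\cE'\,d\cE''.\]
\item For a smooth compactly supported function $\varphi$ on the fiber of $\HH(F_S)$,
\[\int_{\Gamma(\cE'',\cE')}\varphi=e^{-\hchi(\cE'',\cE')}\sum_{s\in\Hom(\cE',\cE''\omega)}\widehat\varphi(s).\]
\end{enumerate}
\end{Prop}

\begin{proof}
(1) is the Iwasawa decomposition $GL_p(F_S)=P(F_S)\bK$. In the coordinates given by the two frames and the splitting, the product measure is the left Haar measure of the parabolic group $P(F_S)$.

(2): By \eqref{cx}, the map $\Gamma\to\HH(F_S)$ has compact kernel and closed cocompact image. The annihilator of the image is the dual of the $\fo$-module $\Ext^1(\cE'',\cE')$. Since the sheaves are flat over $\fo$, we have $\Ext^2=0$, and by Serre duality this dual is $\Hom(\cE',\cE''\omega)$. The volume of the kernel divided by the covolume of the image is $e^{-\hchi(\cE'',\cE')}$. Now apply Poisson summation.
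\end{proof}

Put $h^1(\cA,\cE)=h(\cA,\cE)+h(\cE,\cA\omega)-\hchi(\cA,\cE)$.

\begin{Cor}\label{hall}
\begin{enumerate}
\item The extensions of $\cE''$ by $\cE'$ lying in a bounded set have volume $\ll\exp(h(\cE',\cE''\omega)-\hchi(\cE'',\cE'))$.
\item We have $h^1(\cA,\cE')\ge-O(1)$. For an extension $\cE$ as in {\em (1)},
\[h(\cA,\cE'')\le h(\cA,\cE)+h^1(\cA,\cE')+O(1).\]
\end{enumerate}
\end{Cor}

\begin{proof}
(1) follows from Proposition~\ref{poisson}(2). For (2), let $U\subset\Gamma(\cA,\cE')$ be the image of the unit ball of splittings. Its volume is $\gg e^{-h(\cA,\cE')}$, and comparison with (1) gives the first claim. As $f$ runs over the small maps $\cA\to\cE''$, the sets $f^*\cE+U$ lie in a bounded set. By (1), some point lies in a proportion $\gg e^{-h^1(\cA,\cE')}$ of them. For two such maps, $(f-f_0)^*\cE\in U-U$. This means that $f-f_0$ lifts to a map $\cA\to\cE$ of bounded norms.
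\end{proof}

\subsection{Sheaves of rank one}
A sheaf of rank one is $\cA=I_Z\cA^+$, where $\cA^+=\det\cA$ and $Z=Z(\cA)$ is a finite subscheme of $\cC$. Put $|Z|=\#\cO_Z$. The map $A\to\det A$ extends over $R$; let $\theta$ be the determinant of $V(A)\to V(\det A)$. The degree of $\det\mathrm R\Gamma(\cA^+\omega^N)$ exceeds that of $\det\mathrm R\Gamma(\cA\omega^N)$ by $\log|Z|-\log|\theta|$. So Riemann--Roch gives
\[\Delta(\cA)\equiv2\log|Z|-2\log|\theta|.\]
The line bundles form one free open orbit of $PGL_p$ in $R_A$, whose invariant volume form is the canonical generator of $\det\RHom(A,A)$. Hence the measure on the frames of $\cA$ pushes forward to
\begin{equation}\label{r1measure}
\zeta^*\,|Z|^{-2}e^{\Delta}\,d\rho\,dx\asymp|\theta|^{-2}d\rho\,dx .
\end{equation}
By \cite{Lu}, the subschemes supported at a closed point $P$ satisfy
\begin{equation}\label{hilb}
\sum_Z|Z|^{-w}=\prod_{i\ge1}\big(1-|P|^{i-1-iw}\big)^{-1}.
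\end{equation}
So the sum of $|Z|^{-w}$ over all $Z$ is $\zeta_\fo(w-1)$ times an Euler product converging absolutely for $\operatorname{Re}w>3/2$. Let $\fc$ be its residue at $w=2$. Then $\fc/\zeta^*\to1$ as $S$ grows.

Given an integer $\ell$, let $Z^\flat$ be the union of those $\fp$-primary parts of $Z$ which have order at most $q^\ell$, and let $Z^\sharp$ be the rest.

\begin{Lemma}\label{rankone}
Fix $A$, a unit interval for $x$, and $\eta>0$. The measure of the framed sheaves $\cA$ with $\Delta\le2t$ is
\begin{enumerate}
\item $\ll C_\eta^{\,l}\,e^{(1+\eta)t}$, if $Z$ is supported on a given horizontal divisor of bounded degree and on $l$ given fibers;
\item $\ll e^{(1+2/\ell)t}$, if $Z^\flat$ is given.
\end{enumerate}
\end{Lemma}

\begin{proof}
We claim that $|\theta|^{-\sigma}$ is locally integrable on $R_A(F_S)$ for $\sigma<1$, uniformly in $A$. The stack of rank one sheaves is the product of the Picard stack and the stack of sheaves with trivialized determinant, so it suffices to treat one $A$. For $\fp\notin S$, the integral of $|\theta|_\fp^{-\sigma}$ over $R_A(\fo_\fp)$ is at most $\sum|Z|^{\sigma-2}$, summed over the $Z$ lying over $\fp$. This is finite by \eqref{hilb}. Each divisor of a log resolution of $\{\theta=0\}$ has a general $\fo_\fp$-point for infinitely many $\fp$. So the log canonical threshold is at least $1$, and the claim follows over every local field (see \cite{Ig}).

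By \eqref{r1measure}, the frames belonging to one $Z$ therefore have measure $\ll(e^t/|Z|)^{1+\eta}$. By \eqref{hilb}, the sum of $|Z|^{-1-\eta}$ over the subschemes supported on one fiber, or on a horizontal divisor of bounded degree, is bounded uniformly. This proves (1). It also shows that $\ll q^{i(1+1/2\ell)}$ subschemes over $\fp$ have order $q^i$. So $\sum|Z^\sharp|^{-1-2/\ell}$ converges, which proves (2).
\end{proof}

\section{Wall-crossings}

This section contains the upper bounds. We work at a {\em scale} $(m,n)$, where $m$ is a large constant and $n\to\infty$. From now on, the constants in $O(\cdot)$ depend only on $r$, $g$ and a size bound $\Lambda$, and all ranks are at most $r$. We choose $m$ after these, then $N$ and the bounded sets. The constants in $\ll$ and $o(\cdot)$ may depend on all such choices. Thus the bounded errors of Section~2 are $o(n)$.

The {\em class} of a framed sheaf consists of its rank, its determinant, and unit intervals containing $x$ and $\Delta$. If $\nu$ and $\Delta$ are bounded by powers of $n$, then so is the number of classes, by the Mordell--Weil theorem. We may then fix the class in any upper bound.

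\subsection{Stability}
Put
\[\bar\nu=\Big(\frac{\slo}{m},\ \frac{2my}{n},\ \frac{j}{\sqrt n}\Big),\qquad\mu=\frac{\slo}{2m}+\frac{my}{n},\qquad\delta=\frac\Delta n .\]
If $\bar\nu=(a,a',a'')$, then $\mu=(a+a')/2$ and
\begin{equation}\label{hodge}
\nu^2/n=aa'-|a''|^2=\mu^2-(a-a')^2/4-|a''|^2 .
\end{equation}

\begin{Def}
A framed sheaf $\cE$ is {\em $\ep$-stable} if $\mu(\cG)\le\mu(\cE)-\ep$ for every saturated subsheaf $0\ne\cG\ne\cE$ with $\slo G\ge\slo E-m^3$. It is {\em semistable} if it is $(-1/m)$-stable.
\end{Def}

These notions are invariant under $\cE\mapsto\cE[\lambda]$. We take $-1/m\le\ep\le1$ and put $\bar\ep=|\ep|+1/m$.

\begin{Lemma}\label{bog}
Let $\cE$ be semistable of rank $k$.
\begin{enumerate}
\item Let $\cA$ have rank one, with $|\slo E-\deg A|\le m^2$ and $\mu:=\mu(\cE)-\mu(\cA)\le\Lambda$. Let $l\le k$ be the rank of the subsheaf generated by the maps $f:\cA\to\cE$ with $\|f\|<1$. Then $h(\cA,\cE)\le n\,(l\mu^2/2+O(1/m))$.
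\item $\delta(\cE)\ge-O(1/m)$. If $k\ge2$ and $\cE$ is $\ep$-stable, then $\delta(\cE)\ge\ep^2-O(1/m)$.
\item If $\delta(\cE)\le\Lambda$ and $\cG$ is a torsion-free quotient of bounded degree, then the first two coordinates of $\bar\nu(\cG)-\bar\nu(\cE)$ are at least $-O(1)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1): Run through the successive minima with $\|f\|<1$, and keep those that raise the rank of the generated subsheaf. Let $e^{-y_1}\le\dots\le e^{-y_l}$ be their norms and $\cE_1\subset\dots\subset\cE_l$ the saturations. Put $d_i=\deg(E_i/E_{i-1})-\deg A\ge0$. Since $\dim\Hom(A,E_i)\le\sum_{j\le i}(d_j+1)$, we have $h\le\sum(d_i+1)y_i+o(n)$. Put $a_i=d_i/m$ and $a_i'=2my_i/n$. Lemma~\ref{eff} and semistability give $\sum_{j\le i}(a_j+a_j')\le2i\mu'$, where $\mu'=\mu+2/m$. As the $a_i'$ are positive and decreasing, partial summation gives
\[\sum a_ia_i'\le\sum a_i'(2\mu'-a_i')\le l\mu'^2.\]

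(2), (3): Given $m^{-1/2}\le\mu\le O(1)$, choose a framed line bundle $\cA$ with $\Delta(\cA)=o(n)$ and $\bar\nu(\cE)-\bar\nu(\cA)=(\mu,\mu,0)+O(1/m)$. Such bundles can be chosen in a bounded set, since the Picard scheme is proper. By Lemma~\ref{eff} and semistability, there is no nonzero small map $\cE\to\cA\omega$. So Corollary~\ref{hall}(2) and Proposition~\ref{RR} give
\begin{equation}\label{mink}
h(\cA,\cE)\ge n\big(k\mu^2/2-\delta(\cE)/2k-O(1/m)\big).
\end{equation}
Comparing with (1) for $\mu=1$ gives the first claim of (2). For the second we may assume $\ep\ge2m^{-1/2}$, and we take $\mu=\ep/2$, for which $h=0$. For $\mu=\sqrt\Lambda+1$, the comparison forces $l=k$. Then every quotient $\cG$ has a filtration with rank one factors, each receiving a nonzero map of norm at most $1$ from $\cA$. Now (3) follows from Lemma~\ref{eff}.
\end{proof}

Part (1) is an arithmetic form of the Le Potier--Simpson bound \cite{HL}. Part (2) is an approximate Bogomolov inequality; exact ones for hermitian bundles are due to Moriwaki \cite{Mo}. By (3), when $\delta\le\Lambda$ the semistability inequality holds for all subsheaves of bounded degree, not only for those in the definition.

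\subsection{Harder--Narasimhan filtrations}
Call $\cE$ {\em tame} if every torsion-free quotient $\cG$ with $\slo G\le\slo E+m^5$ has $\slo G\ge\slo E-m^2$ and $y(\cG)\ge y(\cE)-\sqrt m\,n$. The conclusion of Lemma~\ref{bog}(3) implies tameness.

\begin{Lemma}\label{HN}
\begin{enumerate}
\item A tame sheaf which is not $\ep$-stable has a filtration with $l\ge2$ semistable factors $\cG_i$ such that $\mu_i\ge\mu_{i+1}-O(\bar\ep)$.
\item If $\delta\le O(1)$ and all $\mu_i-\mu=O(1)$, then all $\delta_i$ and $\bar\nu_i-\bar\nu$ are $O(1)$.
\item Consider such filtered sheaves with $\delta_i=O(1)$ and $\slo G_i-\slo E=O(m)$. With respect to $\prod d\cG_i$, their measure has density at most
\[\exp\Big(\tfrac12\big(\Delta-\textstyle\sum\Delta_i\big)+\gamma\sum_{i<j}k_ik_j(y_i-y_j)+O(\bar\ep n)\Big).\]
\end{enumerate}
\end{Lemma}

\begin{proof}
(1): Consider the filtrations of length at least two whose terms $\cE_i$ have $\slo E_i\ge\slo E-m^4$. To each, attach the signed area between the polygon with vertices $(\rk\cE_i,\ \rk\cE_i\cdot\mu(\cE_i))$ and its chord. By tameness the areas are bounded above. Choose a filtration within $m^{-2}$ of the supremum. Its area is at least $-O(\bar\ep)$, and if $l\ge3$, deleting a term gains at most $m^{-2}$. This gives the inequalities. So $\mu(\cE_i)\ge\mu-O(1)$, and tameness gives $\slo E_i\ge\slo E-O(m^{5/2})$. A subsheaf violating the semistability of a factor could therefore be inserted, with a gain of at least $1/m-o(1)$. This is impossible.

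(2) follows from \eqref{var}, \eqref{hodge} and Lemma~\ref{bog}(2).

(3): By Corollary~\ref{hall}(1) and \eqref{half}, it suffices to show that $h(\cG_i,\cG_j\omega)=O(\bar\ep n)$ for $i<j$. By Lemma~\ref{bog}(3), the space $\Hom(G_i,G_j\omega)$ has dimension $O(m)$. For $f\ne0$, apply Lemma~\ref{eff} to the map from the coimage of $f$ to its saturated image. Semistability gives $-\log\|f\|\le O(\bar\ep n/m)$.
\end{proof}

Counting by such filtrations goes back to Harder and Narasimhan \cite{HN}. For sheaves on a surface over a finite field it was used by Yoshioka \cite{Yo}.

\subsection{Sheaves with a section}
Fix $\cA$ of rank one, and let $\cE$ range over a class of rank $k$. Assume that $\delta=\delta(\cE)$, $\delta(\cA)$ and $|\bar\nu(\cE)-\bar\nu(\cA)|$ are at most $\Lambda$, and put $c=k(\mu(\cE)-\mu(\cA))$. A {\em pair} is $(\cE,s)$ with $s:\cA\to\cE$ nonzero and small. A set of pairs has {\em size} $\Sigma$ if its measure is at most $\exp\frac n2(\delta+\Sigma)$. For a pair, let $\cA'$ be the saturation of $s(\cA)$, and put $\cE'=\cE/\cA'$ and $\alpha=\mu(\cA')-\mu(\cA)$.

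\begin{Prop}\label{upper}
\begin{enumerate}
\item The semistable sheaves of a class with $\delta\le\Lambda$ have measure at most $\exp n(\delta+O(1/m))$.
\item The pairs with $\cE$ semistable have size $\Sigma_k(\delta,c)+O(1/m)$, where
\[\Sigma_k(\delta,c)=c^2+\tfrac{k-1}{k}(\delta-c^2)^+ .\]
\end{enumerate}
\end{Prop}

\begin{proof}
We omit errors $O(1/m)$. First, (2) implies (1). Indeed, choose $\cA$ as in \eqref{mink} with $c^2=\delta+C/m$ for a large constant $C$. Then every semistable $\cE$ belongs to a pair. Together, (1) and (2) give
\begin{equation}\label{moment}
\int_{\rm semistable}e^{h(\cA,\cE)}\,d\cE\le\exp\tfrac n2\big(\delta+\max(\delta,c^2)\big).
\end{equation}

We prove (2) by induction on $k$. Let $k=1$. By Lemma~\ref{bog}(1), there are at most $e^{nc^2/2}$ choices for the composite $\cA\to\cE^+$. It confines $Z(\cE)$ to $\operatorname{div}s\cup Z(\cA)$. By Lemma~\ref{eff}, this set lies on a horizontal divisor of bounded degree and $o(n)$ fibers. So Lemma~\ref{rankone}(1) applies.

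Let $k\ge2$. Then $0\le\alpha\le c/k$, and $\cE'$ is tame by Lemma~\ref{bog}(3). Let $\cG_1,\dots,\cG_l$ be the factors of $\cE'$ given by Lemma~\ref{HN}, with $l=1$ if $\cE'$ is semistable. Measure slopes from $\cA'$: put $\mu_i=\mu(\cG_i)-\mu(\cA')$, $c_i=k_i\mu_i$ and $c'=\sum c_i=c-k\alpha$. Semistability of $\cE$ gives $\mu_l\ge c'/k$, and $\sum k_i(\mu_i-c'/k)=c'/k$. Hence
\begin{equation}\label{window}
c'/k\le\mu_i\le2c'/k .
\end{equation}
As in Lemma~\ref{HN}(2), all normalized invariants of $\cA'$ and the $\cG_i$, relative to $\cA$, are $O(1)$.

We now add up logarithmic measures in units of $n/2$. The choice of $\cA\to\cA'$ gives $\alpha^2+\delta(\cA')$. By Corollary~\ref{hall}(1), \eqref{half} and Lemma~\ref{HN}(3), the extensions give $\delta-\delta(\cA')-\sum\delta_i$, together with a weight $\prod_ie^{h(\cA'\omega^{-1},\cG_i)}$. Integrating this weight by \eqref{moment}, we find that the pairs have size
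\[\alpha^2+\sum_i\max(\delta_i,c_i^2).\]
By \eqref{var}, \eqref{hodge} and Lemma~\ref{bog}(2), the $\delta_i$ lie in the simplex
\[\delta_i\ge0,\qquad\sum\delta_i/k_i\le\sum c_i\mu_i+(\delta-c'^2)^+/k .\]
The size is convex and increasing in the $\delta_i$. So it is largest at a vertex where only one $\delta_j$ is nonzero, and there it is at most
\begin{equation}\label{vertex}
\alpha^2+\Sigma_k(\delta,c')-\sum_{i\ne j}k_jc_i(2\mu_j-\mu_i).
\end{equation}
The last sum is nonnegative by \eqref{window}. Finally, $\Sigma_k(\delta,c)-\Sigma_k(\delta,c')\ge(c^2-c'^2)/k\ge\alpha^2$.
\end{proof}

The next result says that near $c=1$, dividing by a section almost always preserves stability, in both directions.

\begin{Prop}\label{rare}
Suppose also that $k\ge2$, $|c-1|\le\eta$ and $\delta\le1+\eta$, where $\eta\ge1/m$. Let $\eta,\ep,\ep'>0$ be small. There is $\kappa=\kappa(r)>0$ such that, up to $O(\eta)$:
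\begin{enumerate}
\item The pairs with $\cE$ semistable and $\alpha\ge\alpha_0$ have size $1-\alpha_0/2$.
\item The pairs with $\alpha\le\eta$, $\cE$ $\ep$-stable and $\cE'$ not $\ep'$-stable have size $1-\kappa\ep+O(\ep')$.
\item For $k=2$, the pairs with $\alpha\le\eta$, $\cE$ $\ep$-stable and $|Z(\cE')^\flat|\le e^{2n/\ell}$ have size $1-\ep^2/2+O(1/\ell)$.
\item The pairs with $\alpha\le\eta$, $\cE'$ semistable, $\cE$ not $\ep$-stable, and all quotients of $E$ of slope at least $\deg A+m/2r$, have size $1-\kappa+O(\ep)$.
\end{enumerate}
\end{Prop}

\begin{proof}
We omit the permitted errors.

(1): Here $c'=1-k\alpha$, so \eqref{vertex} is at most $1-\alpha+\alpha^2$, and $\alpha\le1/2$.

(2): Filter $\cE'$ by Lemma~\ref{HN} with $\ep'$. Now $l\ge2$, and $\ep$-stability improves the lower bound in \eqref{window} by $\ep/k$. So the last sum in \eqref{vertex} is at least $\ep/k^2$.

(3): Let $\widetilde\cE$ be the pushout of $\cE$ along $\cA'\to\cA'^+$. The map $\cE\to\widetilde\cE$ has bounded norms and changes $x$ by $o(n)$. By Lemma~\ref{eff}, applied to subsheaves and to quotients, $\widetilde\cE$ is $(\ep-o(1))$-stable. By \eqref{var}, $\delta(\widetilde\cE)=\delta-2\delta(\cA')$. So Lemma~\ref{bog}(2) gives $2\delta(\cA')\le1-\ep^2$. Put $\cB=\cA'\omega^{-1}$. Lemma~\ref{bog}(1) and Proposition~\ref{RR} give $h(\cB,\widetilde\cE)\le n/4$ and $h^1(\cB,\cA'^+)\le n\delta(\cA')/2$. By Corollary~\ref{hall}(2),
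\[h(\cB,\cE')\le n(1/2-\ep^2/4).\]
There are $e^{O(n/\ell)}$ choices for $Z(\cE')^\flat$, so by Lemma~\ref{rankone}(2) the sheaves $\cE'$ have measure at most $\exp\frac n2(\delta(\cE')+O(1/\ell))$. Use these two bounds in place of \eqref{moment}.

(4): The sheaf $\cE$ is tame, by Lemma~\ref{bog}(3) for $\cE'$ and Lemma~\ref{eff}. Let $\cG_1,\dots,\cG_l$ be its factors, with slopes $\mu_i$ measured from $\cA$. Put $c_i=k_i\mu_i$, so that $\sum c_i=1$. Since $\cE'$ is semistable of slope $1/(k-1)$, all $\mu_i\le1/(k-1)$. Also $\mu_l\le1/k$, so $\cG_l$ is not a quotient of $\cE'$. Thus $s$ has nonzero image in $\cG_l$. If $k_l=1$, then Lemma~\ref{eff} and the hypothesis on $E$ give $c_l\ge1/4r$. If $k_l\ge2$, then $c_l\ge1-(k-2)/(k-1)$. So all $c_i\ge1/4r^2$.

Now apply Lemma~\ref{HN}(3), with \eqref{moment} for $i<l$ and Proposition~\ref{upper}(2) for $i=l$. The pairs have size
\[\sum_{i<l}\max(\delta_i,c_i^2)+\Sigma_{k_l}(\delta_l,c_l),\]
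where $\delta_i\ge0$ and $\sum\delta_i/k_i\le\sum c_i\mu_i$. Put $k_j'=k_j$ for $j<l$ and $k_l'=k_l-1$. At the $j$-th vertex, the size equals
\[1-\sum_{i\ne j}c_i\big(1+c_j-(k_i+k_j')\mu_i\big).\]
Either $k_i+k_j'\le k-1$ or $i=l$, so $(k_i+k_j')\mu_i\le1$. Hence the size is at most $1-c_j(1-c_j)$.
\end{proof}

\subsection{Change of stability}

\begin{Prop}\label{wall}
There is $\vartheta=\vartheta(r,g)<1$ with the following property. Let $0\le t\le\Lambda n$. Consider the tame sheaves with given rank and determinant, with $x$ in a unit interval and $\Delta\le t$, which are not $\ep$-stable and satisfy one of these conditions:
\begin{itemize}
\item[(a)] $E$ is not exceptional (in this case put $1/m'=0$);
\item[(b)] $\cE$ is semistable at a second scale $(m',n')$ with $n/\Lambda\le n'\le\Lambda n$, and all quotients of $E$ have slope at least $\slo E-\Lambda m$.
\end{itemize}
They have measure at most $\exp(\vartheta t+O(\bar\ep+1/m')n)$.
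\end{Prop}

\begin{proof}
Take the filtration of Lemma~\ref{HN}. Let $a_i,a_i'$ be the first two coordinates of $\bar\nu_i-\bar\nu$, and use the scalar product with weights $k_i$. Put $\lambda=0$ in case (a) and $\lambda=m'^2n/m^2n'$ in case (b). The partial sums $P_i=\sum_{j\le i}k_j(a_j+\lambda a_j')$ are negative in case (a), since $E$ is stable. In case (b) they are at most $O(1/m)$. Since $\mu_i-\mu_{i+1}\ge-O(\bar\ep)$, the identity
\begin{equation}\label{abel}
\langle a+\lambda a',a+a'\rangle=2\sum_iP_i(\mu_i-\mu_{i+1})
\end{equation}
gives, on completing squares,
\[\tfrac12\|a\|^2+(1+\lambda)\langle a,a'\rangle\le O\big((1+\lambda)\bar\ep^2+1/m'^2\big).\]
Also $-O(1)\le\Var/n\le\langle a,a'\rangle$ by \eqref{var} and \eqref{hodge}. So $\Var\le O(\bar\ep+1/m')n$ and $\delta_i=O(1)$. Moreover $\|a\|=O(1)$ in case (a), and in case (b) with $m'\le m$.

In case (b), Lemma~\ref{bog}(3) at the second scale shows that the partial sums of $k_i(y_i-y)$ are at most $O(n/m')$. If $m'>m$, it follows that the partial sums of $k_ia_i$ are at least $-O(1)$. They are at most $O(1)$ by hypothesis. So $\|a\|=O(1)$ in all cases.

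Lemma~\ref{HN}(3) and Proposition~\ref{upper}(1) now apply. Up to the permitted error, the logarithm of the measure is at most
\[\tfrac12\Delta+\tfrac{k-1}{2k}(\Delta+k\Var)+Y,\qquad Y=\gamma\sum_{i<j}k_ik_j(y_i-y_j).\]
In case (b), $Y$ is a positive combination of the partial sums of $k_i(y_i-y)$. So $Y\le O(n/m')$, and we are done.

In case (a), let $r_i$ be the rank of the $i$-th term $E_i$ of the filtration, and put $J_i=-kmP_i$. Then $J_i-\gamma r_i(k-r_i)=\chi(E_i,E/E_i)\ge1$. So $\gamma r_i(k-r_i)\le\vartheta_0J_i$ for some $\vartheta_0(r,g)<1$, which we take at least $1-1/r$. Up to $O(\bar\ep n)$, \eqref{abel} gives
\[Y=\frac nm\sum_i\gamma r_i(k-r_i)(\mu_i-\mu_{i+1})\le\vartheta_0\frac nm\sum_iJ_i(\mu_i-\mu_{i+1})\le-\frac{\vartheta_0k}{2}\Var .\]
Since $\Delta+k\Var\ge-O(n/m)$, we may take $\vartheta=(1+\vartheta_0)/2$.
\end{proof}

\section{The Mass Formula}

We now turn the upper bounds into an asymptotic formula. Let $\psi\ge0$ be smooth and compactly supported on $R^b_L(F_S)\times\RR^2$. In this section $\deg L$ need not be prime to $r$. Put
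\[I(\psi)=\frac{\zeta^*\fc}{2r}\int\psi(\rho,t,z)\,e^t\,d\rho\,dt\,dz .\]
Let $\mathsf m_n$ be the measure $e^{-n}\psi(\rho(\cE),\Delta(\cE)-n,x(\cE))\,d\cE$ on the sheaves of rank $r$ and determinant $L$ that are semistable at scale $(m,n)$.

\begin{Thm}\label{mass}
Let $r\ge1$, $b$ and $\beta>0$ be given. If $m$ is large, and $N$ is large in terms of $m$, then the following hold for every $\psi$ as $n\to\infty$.
\begin{enumerate}
\item The total mass of $\mathsf m_n$ differs from $I(\psi)$ by at most $\beta I(\psi)+o(1)$.
\item If $r\ge2$, the sheaves for which some fiber $\cE_\fp$ has a quotient of slope less than $-m$ have mass at most $\beta I(\psi)+o(1)$.
\item Let $\cU$ be a nonempty open substack of the stack of sheaves of rank $r$ and determinant $L$. The sheaves with $\cE_\fp\notin\cU$ have mass $\ll1/q$, uniformly for $q$ up to any fixed power of $n$.
\end{enumerate}
\end{Thm}

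For $r=1$, we have
\[\sum_Z\psi(\rho,2\log|Z|-T,z)=e^T\Big(\frac\fc2\int\psi(\rho,t,z)e^t\,dt+o(1)\Big)\]
as $T\to\infty$, and the sum is always $\ll e^T$. So (1) follows from \eqref{r1measure} by dominated convergence. For (3), $\cU$ contains $L_\fp$ for almost all $\fp$, and the sum of $|Z|^{-2}$ over the nonempty $Z$ lying over $\fp$ is $\ll1/q$.

The rest of the section treats $r\ge2$ by induction. We choose positive constants
\[\ep_r,\ \dots,\ \ep_2,\ 1/\ell,\ \alpha_2,\ \dots,\ \alpha_r,\ \alpha_{r+1}=\sigma,\ 1/m,\]
each small in terms of $r$, $g$ and the preceding ones. A sheaf of rank $k\ge2$ is {\em good} if it is $\ep_k$-stable. By Proposition~\ref{wall}(b) with equal scales, we may restrict $\mathsf m_n$ to good sheaves.

\subsection{Lowering the rank}
Let $\cA=\omega^{-a}$, with a fixed frame, where $a$ is an integer such that $\chi_0:=\chi(A,E)=m+O(1)$. Over $R^b$, the spaces $\Hom(A,E)$ form a vector bundle. Let $\varphi(\rho,s)$ be a smooth function on it which, on each fiber, is a positive multiple of a product of Gaussians and indicator functions of lattices. Normalize it by $\int\varphi\,ds=1$, for the measure defining $\hchi(\cA,\cE)$.

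For real $t,z$, put $u=\chi_0z/r-t/2r$. By Proposition~\ref{RR}, $\hchi(\cA,\cE)-u$ is a smooth function of $(\rho,\Delta-t,x-z)$. Define
\[\Theta(t,z)=\int_{\rm good}\psi(\rho,\Delta-t,x-z)\,e^{u-\hchi(\cA,\cE)}\sum_{0\ne s:\cA\to\cE}\varphi(\rho,s)\,d\cE\]
on the region
\[\cD=\{0\le u\le\sigma n,\ |t-n|\le1+3ru\}.\]
On the support, $\delta=1+O(\sigma)$ and $\bar\nu(\cE)-\bar\nu(\cA)=(1/r,1/r,0)+O(\sigma)$. A function is {\em negligible} if it and its derivatives are $\ll e^{t+u-\sigma n}$ on $\cD$. No cutoff below depends on $(t,z)$. So differentiating only changes the test function, and each estimate also holds for derivatives.

Put $T=\exp(n/m^3|S|)$. A {\em chain} $\bA$ of level $k$ consists of framed rank one sheaves $\cA_j$ and nonzero maps $f_j:\cB_j\to\cA_j$ for $k<j\le r$, where
\[\cB_r=\cA,\qquad\cB_j=\cA_{j+1}\omega^{-1}\quad(k\le j<r).\]
We require $\|f_j\|_v\le T$ for $v\in S$, and $\mu(\cA_j)-\mu(\cA)\le\alpha_j$. The measure $d\bA$ integrates over the $\cA_j$ and sums over the $f_j$. For $\cE$ of rank $k$ with $\det E\otimes\bigotimes A_j=L$, put $(\cG_i)=(\cA_r,\dots,\cA_{k+1},\cE)$ and
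\[\chi_\bA=\sum_{i<j}\hchi(\cG_j,\cG_i),\qquad\Delta_\bA=-\sum_{i,j}\hchi(\cG_i,\cG_j),\qquad x_\bA=\sum_ix(\cG_i).\]
We shall meet integrals
\[\Theta_k=\int d\bA\int_{\rm good}e^{-\chi_\bA}\sum_{0\ne s:\cB_k\to\cE}\Psi_\bA\big(\rho(\cE),s,\Delta_\bA-t,x_\bA-z\big)\,d\cE .\]
Here the chains lie in a bounded set, and $s$ lies in a vector bundle over $R$. The function $\Psi_\bA$ is smooth. It is supported over a fixed compact subset of $R(F_S)\times\RR^2$ on which all quotients of $E$ have slope at least $-b$. Its derivatives decay rapidly in the $\|s\|_v$ and $\|f_j\|_v$, uniformly in $\bA$. Let $\Xi_k$ be the same integral with the sum replaced by the term $s=0$. We start from $\Theta_r=\Theta$.

It remains to define goodness in rank one. For $k=1$, \eqref{var} expresses $\Delta(\cE)$, up to a bounded error, in terms of $\bA$, $\Delta_\bA$ and $x_\bA$. Let $D(\bA)$ be the value of this expression at $\Delta_\bA=n$, $x_\bA=n/2m$. On the support, $\Delta(\cE)=D(\bA)+O(\sigma n)$. Let $\cE^\sharp\supset\cE$ be obtained by removing $Z^\flat$ and keeping the frame. Call $\cE$ {\em good} if
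\[\Delta(\cE^\sharp)\le D(\bA)-2n/\ell .\]
This does not depend on $Z^\flat$ and is invariant under $\cE\mapsto\cE[\lambda]$. On the support, a sheaf that is not good has $|Z^\flat|\le e^{2n/\ell}$.

\begin{Lemma}\label{step}
For $2\le k\le r$, there is an integral $\Theta_{k-1}$ such that $\Theta_k-\Theta_{k-1}-\Xi_{k-1}$ is negligible.
\end{Lemma}

\begin{proof}
By Lemma~\ref{eff}, the first two coordinates of $\bar\nu(\cA_j)-\bar\nu(\cA)$ are $O(\alpha_j)$. On the support, \eqref{var} and \eqref{hodge} show that all other normalized invariants are $O(1)$, that $\delta(\cE)\le1+O(\alpha_{k+1})$, and that $c=1+O(\alpha_{k+1})$ with respect to $\cB_k$. Maps of norm $\ll T$ become small after a rescaling of their source, which changes $\mu$ by $O(m^{-2})$. So the results of Section~3 apply to them. By Proposition~\ref{upper}(2) in rank one and by \eqref{half}, for fixed classes,
\[\int e^{-\chi_\bA}\,d\bA\le\exp\tfrac n2\big(1-\delta(\cE)+O(\alpha_{k+1})\big).\]
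Hence a set of pairs $(\cE,s)$ having size $\Sigma$ for each chain contributes at most
\begin{equation}\label{contrib}
\exp\tfrac n2\big(1+\Sigma+O(\alpha_{k+1})\big).
\end{equation}

Factor $s$ as $f_k:\cB_k\to\cA_k$ followed by a saturated inclusion, and put $\cE'=\cE/\cA_k$. We make four changes, each of which is negligible.
\begin{itemize}
\item We discard the terms with some $\|f_k\|_v>T$, by rapid decay and \eqref{moment}.
\item We discard those with $\mu(\cA_k)-\mu(\cA)>\alpha_k$, by Proposition~\ref{rare}(1).
\item We discard those with $\cE'$ not good, by Proposition~\ref{rare}(2), (3).
\item We add those with $\cE'$ good and $\cE$ not good, by Proposition~\ref{rare}(4).
\end{itemize}
By Proposition~\ref{poisson}(1), what remains is an integral over chains $\bA'$ of level $k-1$, over good $\cE'$, and over all of $\Gamma(\cE',\cA_k)\times\bK$. We have
\[\Delta_\bA\equiv\Delta_{\bA'},\qquad x_\bA\equiv x_{\bA'},\qquad\chi_\bA+\hchi(\cE',\cA_k)\equiv\chi_{\bA'},\]
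modulo smooth functions of the extension and of the points $\rho$. Also $s$ is an algebraic function of these variables and of $f_k$, linear in $f_k$, with $\|s\|_v\asymp\|f_k\|_v$. So after integration over $\bK$, the integrand is $e^{\hchi(\cE',\cA_k)-\chi_{\bA'}}$ times a smooth compactly supported function on $\HH(F_S)\times\RR^2$. Its derivatives decay rapidly in the $f_j$, uniformly in $\bA'$. Let $\Psi_{\bA'}$ be its Fourier transform along $\HH$, and apply Proposition~\ref{poisson}(2).
\end{proof}

Alternating a quotient by a section with a Fourier transform is modeled on Laumon's construction of automorphic sheaves on a curve \cite{La}. The induction on the rank resembles Siegel's computation of the volume of the space of lattices \cite{Si}.

\subsection{Dedekind zeta functions}

\begin{Lemma}\label{bottom}
Up to a negligible function, $\Theta_1$ is a function $\Xi_0$ such that, for fixed $z$, $e^{-t/2}\Xi_0$ is a polynomial in $t$ of degree less than $2m$.
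\end{Lemma}

\begin{proof}
Discard the terms with some $\|s\|_v>T$. Fix $\bA$, the framed sheaf $\cE^\sharp$, and $s:\cB_1\to\cE^\sharp$. We must sum over the subschemes $Z^\flat$ of the zero scheme of $s$ that avoid the primes below $Z^\sharp$. Passing from $\cE^\sharp$ to $\cE$ fixes $x_\bA$, adds $2r\log|Z^\flat|$ to $\Delta_\bA$, and multiplies $e^{-\chi_\bA}$ by $|Z^\flat|^{r-1}$. So this is a smooth sum over $|Z^\flat|\asymp X$, where
\[X=\exp\big((t-\Delta_\bA(\cE^\sharp))/2r\big)\ge e^{n/2\ell}.\]
Its Dirichlet series is an Euler product
\[\mathsf Z(w)=\sum|Z^\flat|^{-w}=\prod_\fp\sum_{i=0}^\ell a_i(\fp)q^{-iw}.\]

Write $\operatorname{div}s=D+\operatorname{div}Q$ as in Lemma~\ref{eff}. Then $\deg D\le2m$, and $\operatorname{ht}D$ and $\log|Q|$ are $O(n/m)$. Let $K_i$ be the \'etale $F$-algebra of the points of $D$ of multiplicity at least $i$. Call $\fp$ special if it divides $Q$, or lies below $Z^\sharp$ or $Z(\cB_1)$, or if $D_{\rm red}$ is not \'etale over $\fp$. By the height bound, the discriminants of the $K_i$ and the product of the special primes have logarithm $\ll n$. So there are $o(n)$ special primes. Likewise $Z(\cB_1)$ has $o(n)$ points.

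Let $\fp$ be nonspecial. By \eqref{hilb}, $q^{i-1}+O_\ell(q^{i-2})$ subschemes of length $i$ are supported at a point of $D$ of norm $q$. All but $O_\ell(q^{i-2})$ of them are curvilinear and transverse to $D_{\rm red}$. These lie on $D$ exactly when the multiplicity is at least $i$. The other supports contribute $\ll q^{i-2}$. Hence $a_i(\fp)$ is $q^{i-1}$ times the number of primes of $K_i$ of degree one over $\fp$, with an error $\ll q^{i-2}$. Therefore
\[\mathsf Z(w)=G(w)\prod_{i=1}^\ell\zeta_{K_i}(i(w-1)+1),\]
where $G$ is holomorphic for $\operatorname{Re}w\ge w_0:=1-1/64\ell$. In this region the factor of $G$ at $\fp\mid Q$ is $\ll q$. At another special prime it is $\ll(1+n_\fp)^\ell$, where $n_\fp$ counts the points of $Z(\cB_1)$ over $\fp$. So $|G|\le e^{O(n/m)}$.

By \eqref{QRH} and Littlewood's argument (Borel--Carath\'eodory and the three circles theorem, applied to $\log((w-1)\zeta_K(w)/w)$), every field $K$ of bounded degree satisfies
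\[\frac{w-1}{w}\,\zeta_K(w)\ll_\eta\big(|\mathrm{disc}\,K|\,(1+|\operatorname{Im}w|)\big)^\eta\qquad(\operatorname{Re}w\ge63/64)\]
for all $\eta>0$. Apply Mellin inversion and move the contour to $\operatorname{Re}w=w_0$. The pole at $w=1$ has order at most $2m$. Its residue is $X^r$ times a polynomial in $\log X$, and these residues add up to $\Xi_0$. The remaining integral is bounded by the size of one term times $X^{w_0}e^{O(n/m)}$. By Proposition~\ref{upper}(2) for the pairs $(\cE^\sharp,s)$, its total is bounded by \eqref{contrib} with $k=1$ and $\Sigma=1-1/64\ell^2$. This is negligible.
\end{proof}

\subsection{The leading term}

\begin{Lemma}\label{lead}
On $\cD$, the function $e^{-t-u}\Xi_{r-1}$ and its derivatives are at most $e^{O(n/m)}$. Given $\beta'>0$, for $m$ large, $t=n$ and $0\le u\le2\sqrt n$, it differs from $I(\psi)$ by at most $\beta'I(\psi)+o(1)$.
\end{Lemma}

\begin{proof}
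Put $d_0=\deg A_r-\deg A$ and $x_0=x(\cA_r)$. On the support, the chain determines $t'=\Delta(\cE')$ up to a bounded error. By Proposition~\ref{RR}, again up to a bounded error,
\begin{equation}\label{weight}
\begin{split}
t'-\chi_\bA=t+u&-d_0z-(\chi_0-rd_0)x_0\\
&-\tfrac r2|j(A_r)-j(L)/r|^2-\tfrac r2\Delta(\cA_r).
\end{split}
\end{equation}
Since $\dim\Hom(A,A_r)\le d_0+1$, Lemmas~\ref{eff} and \ref{rankone}(1) show that the chains of a given class have measure at most
\[\exp\big((d_0+1)x_0+\tfrac12\Delta(\cA_r)+O(n/m^2)\big).\]
Here $0\le d_0\le O(\alpha_rm)$ and $x_0\ge-O(n/m^3)$. The good $\cE'$ have measure at most $e^{t'+O(n/m)}$. This proves the first claim.

Now let $t=n$ and $u\le2\sqrt n$. Choose $m'\ge m^2$ so large that the theorem holds in rank $r-1$ at the scales $(m',t')$, with error $\beta'/2$, for the bounded set of sheaves $\cE'$. Suppose $t'\ge n/2$. Then the good $\cE'$ and those semistable at scale $(m',t')$ differ by a set whose measure is exponentially smaller than $e^{t'}$. For $r\ge3$ this is Proposition~\ref{wall}(b), applied in both directions. For $r=2$ it is Lemma~\ref{rankone}(2). In particular, the good $\cE'$ have measure at most $e^{t'+O(n/m^2)}$, by Proposition~\ref{upper}(1) at the second scale. If $t'<n/2$, then \eqref{var} gives $\Delta(\cA_r)+|j(A_r)|^2\ge n/4r$. Since $z\ge n/3m$, it follows from \eqref{weight} that the chains with $d_0\ge1$, or with $mx_0+\Delta(\cA_r)\ge n/m$, contribute $\ll e^{t+u-n/4m}$.

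For the other chains, $f_r$ identifies $A_r$ with $A$, and $\cA_r=Q^{-1}I_W\cA$. Here $Q\in\fo$ is nonzero and taken modulo units, and $W$ is a finite subscheme of $\{Q=0\}$. We have $t'\ge n/2$, and by induction the good $\cE'$ have measure $\ll e^{t'}$. So the integral over $\cE'$, divided by $e^{t+u}$, is bounded by $e^{-\chi_0x_0-r\Delta(\cA_r)/2}$ times a rapidly decreasing function of $f_r$. This bound does not depend on $n$. By \eqref{r1measure}, its integral over the frames of $\cA_r$ is
\begin{equation}\label{dom}
\ll|Q|^{-\chi_0}|W|^{-r}.
\end{equation}
By \eqref{hilb}, the sum $\Pi=\sum_{Q,W}|Q|^{-\chi_0}|W|^{-r}$ converges, and $\Pi\to1$ as $m\to\infty$.

For a fixed chain, the integrand is a multiple of a translate of a fixed nonnegative test function. By induction and dominated convergence, we may replace $d\cE'$ by
\[\frac{\zeta^*\fc}{2(r-1)}\,e^{\Delta'}d\rho'\,d\Delta'\,dx',\]
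with relative error at most $\beta'/2+o(1)$. By \eqref{var}, $d\Delta'dx'/(r-1)=d\Delta_\bA\,dx_\bA/r$.

Take $Q=1$ and $W=\emptyset$. We are integrating over the frame of $\cA_r$, the point $\rho'$, the fiber of $\HH$, and $\bK$. By the Iwasawa decomposition, these variables parametrize the pairs $(\rho,s)$ with $s:A\to E$ injective. Such pairs form a $GL_p$-torsor over the smooth stack of injections $A\to E$ with $\det E=L$. Up to a constant line, the canonical bundle of that stack is $\det\RHom(E',E)$. Its two projections, to $E$ and to $E'$, identify this bundle over $\fo$ with
\[\det\RHom(E,E)\otimes\det\RHom(A,E)^{-1}\]
and with
\[\det\RHom(E',E')\otimes\det\RHom(E',A).\]
So the measure $e^{\Delta'-\hchi(\cE',\cA_r)}$ in the present variables equals $e^{\Delta+\hchi(\cA,\cE)}d\rho\,ds$. As $\int\varphi\,ds=1$, the integral is $e^{t+u}I(\psi)$. Replacing $\cA$ by $Q^{-1}I_W\cA$ multiplies $e^{\hchi(\cA,\cE)}$ by $|Q|^{-\chi_0}|W|^{-r}$. So the total is $\Pi\,e^{t+u}I(\psi)$.
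\end{proof}

\subsection{Differential equations}

\begin{Lemma}\label{pde}
For $t=n$ and $0\le u\le2\sqrt n$, we have $\Theta-\Xi_{r-1}\ll e^{t+u-\sigma n/8}$.
\end{Lemma}

\begin{proof}
Put $\Omega=e^{-t-u}(\Theta-\Xi_{r-1})$. We first bound it on $\cD$. Rescaling $\cE$ by $\lambda$ with $\log|\lambda|=-u/\chi_0$ lowers $h(\cA,\cE)$ by at most $u+o(n)$. After this, $c=(1+\delta)/2+O(1/m)$, so $c^2=\delta+O(\sigma^2)$. By \eqref{moment} and Lemma~\ref{lead}, $\Omega$ and its derivatives are $\ll Y:=e^{C\sigma^2n}$ on $\cD$, with $C=O(1)$.

Let $1\le k\le r-2$. Split $\Xi_k$ into finitely many pieces according to the integer
\[J=\sum_j(\deg E-k\deg A_j)=(r-k)m\,(1+O(\alpha_2)).\]
The map $\cE\mapsto\cE[\lambda]$ preserves $d\cE$, $\rho$, goodness and the section $s=0$. By \eqref{scale}, each piece therefore satisfies
\[\Xi(t-2J\xi,\ z+k\xi)=e^{-(J+k(r-k)\gamma)\xi}\,\Xi(t,z).\]
So $e^{-t-u}\Xi$ is annihilated by an operator $\partial_{\mathbf v}-\lambda_{\mathbf v}$, where $\mathbf v$ is a constant vector with $du(\mathbf v)=1$ and $|dt(\mathbf v)|\le3r$, and
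\[\lambda_{\mathbf v}=r-k-1+O(\alpha_2)\ge1/2 .\]
By Lemma~\ref{bottom}, $e^{-t-u}\Xi_0$ is annihilated by a power of such an operator, with $dz(\mathbf v)=0$ and $\lambda_{\mathbf v}=r-1$. By Lemma~\ref{step}, some product of these operators sends $\Omega$ to a function which is $\ll e^{-\sigma n}$. The product does not depend on $n$.

Suppose that $\Phi\ll Y$ and $(\partial_{\mathbf v}-\lambda_{\mathbf v})\Phi\ll Ye^{(u-\sigma n)/4}$ on $\cD$. From any point of $\cD$, the ray in direction $\mathbf v$ stays in $\cD$ until $u=\sigma n$. Integrating along it gives $\Phi\ll Ye^{(u-\sigma n)/4}$. Removing the operators one at a time, we obtain this bound for $\Omega$.
\end{proof}

\subsection{Proof of Theorem~\ref{mass}}
By Poisson summation,
\[e^{-\hchi(\cA,\cE)}\sum_s\varphi(\rho,s)=\#H^1(\cE\omega^a)\sum_\xi\widehat\varphi(\rho,\xi),\]
where $\xi$ runs over the dual lattice, $\widehat\varphi\ge0$ and $\widehat\varphi(\rho,0)=1$. Let $G(a,u)$ be the integral of this against $e^{-n}\psi(\rho,\Delta-n,x-z)\,d\cE$ over good sheaves. Let $G(a)$ be the part with $\xi=0$. By rescaling, $G(a)=\int\#H^1(\cE\omega^a)\,d\mathsf m_n$. The term $s=0$ contributes $\ll e^{-u}G(a,u)$. So for $u=\sqrt n$ and $u=2\sqrt n$, Lemmas~\ref{lead} and \ref{pde} give
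\[|G(a,u)-I(\psi)|\le\beta'I(\psi)+o(1).\]
Passing from the first value of $u$ to the second dilates every dual lattice, at the infinite places, by a factor $\lambda\to\infty$. Since $\widehat\varphi$ decreases along rays, this divides the sum over $\xi\ne0$ by at least $\lfloor\lambda\rfloor$. Hence $G(a)$ satisfies the same estimate.

Suppose that $H^1(\cE\omega^a)\ne0$. Then some fiber of $\cE\omega^{a-2}$ has a quotient line bundle of negative degree. So $H^0(\cE\omega^{a-2})$ does not surject onto the sections over a flat canonical divisor. It follows that
\[\#H^1(\cE\omega^{a-3})\ge2\,\#H^1(\cE\omega^{a-2})\ge2\,\#H^1(\cE\omega^a).\]
For every sheaf, $\#H^1(\cE\omega^{a-3})\ge\#H^1(\cE\omega^a)$. So the sheaves with $H^1(\cE\omega^a)\ne0$ contribute at most $G(a-3)-G(a)\le2\beta'I(\psi)+o(1)$ to $G(a)$. With $\beta'=\beta/3$, this proves (1) and (2).

For (3), insert the indicator function of $\cE_\fp\notin\cU$ into $\Theta$. On $\Gamma(\cE',\cA_k)$, a weight depending only on the fibers at $\fp$ factors through $\Ext^1(\cE',\cA_k)/\fp$. Expand it in characters. The sum in Proposition~\ref{poisson}(2) then runs over $s:\fp\cA_k\omega^{-1}\to\cE'$. Its coefficients again depend only on the fibers at $\fp$, and have absolute value at most $1$. So Lemmas~\ref{step}, \ref{bottom} and \ref{pde} hold uniformly in $\fp$, with two changes. We multiply $\cB_j$ by $\fp$ for $j<r$, which changes $x$ by $\log q=o(n)$. And we put the $\fp$-primary part of $Z$ into $Z^\sharp$, which changes $\log|Z^\flat|$ by $o(n)$.

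It remains to bound the new $\Xi_{r-1}$, for $u=\sqrt n$. Each of its terms is weighted by the proportion of extensions of $\cE'_\fp$ by $(\cA_r)_\fp$ that lie outside $\cU$. The stack of injections $A\to E$ is irreducible and dominates the stack of sheaves $E$. So there is a nonempty open substack $\cU'$ in rank $r-1$ such that the proportion is $\ll1/q$ whenever $\cE'_\fp\in\cU'$ and $(\cA_r)_\fp=\cA_\fp$. By induction and \eqref{dom}, the chains with $\fp\nmid Q$ contribute $\ll e^{t+u}/q$. So do the chains with $\fp\mid Q$, by \eqref{dom}, and those discarded in the proof of Lemma~\ref{lead}. \qed

\section{Rational Points}

In this section we deduce the count of rational points. Let $r\ge2$ be prime to $\deg L$. By approximation, we may assume that the adelic metric is smooth. The obstruction to a universal bundle on $C\times M$ is killed by $r$ and by $\chi(E)$, so it vanishes. Take $S$ so large that the relative moduli space $\cM$ is smooth and projective over $\fo$, carries a universal bundle, and defines the metric outside $S$.

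\subsection{Models}

\begin{Lemma}\label{thin}
The set $M^{\rm exc}$ is thin. There is a nonempty open subset $\cU\subset\cM$ whose geometric points have no subbundle $E'$ with $\chi(E',E/E')<0$.
\end{Lemma}

\begin{proof}
For stable $E$, finitely many ranks and degrees of $E'$ give $\chi=\chi(E',E/E')\le0$. For each of them, the pairs $E'\subset E$ form an open subset of the stack of extensions. If nonempty, it is a geometrically irreducible variety of dimension $\dim M+\chi$. For $\chi<0$ it does not dominate $M$. For $\chi=0$ it dominates a Picard variety through $\det E'$, so it is not birational to $M$.
\end{proof}

A {\em model} of $E\in M(F)$ is an isomorphism class of sheaves with generic fiber $E$. The metric on $K_M$ defines its discriminant $\Delta$, without a frame. Since $\cM$ is proper, exactly one model has stable fibers. We call it {\em minimal}. It has $\Delta=\log H(E)$.

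Let $0\to G^+\to\cE_\fp\to G^-\to0$ be exact, and put $\cE_1=\ker(\cE\to G^-)$. Then $(\cE_1)_\fp$ is an extension of $G^+$ by $G^-$, and $\fp\cE=\ker(\cE_1\to G^+)$. Additivity of $\hchi$ gives
\begin{equation}\label{langton}
\begin{gathered}
\Delta(\cE_1)=\Delta(\cE)-2J\log q,\\
J=\rk G^-\deg G^+-\rk G^+\deg G^-.
\end{gathered}
\end{equation}
By Langton's theorem \cite{Lg}, finitely many such steps with $J\ge1$ lead from $\cE^{\vee\vee}$ to the minimal model.

Let $\tau_S$ be the measure on $M(F_S)$ defined by the metric. By the definition of $\tau$, we have $\zeta^*\int\phi\,d\tau_S\to\int\phi\,d\tau$ as $S$ grows. The same then holds with $\fc$ in place of $\zeta^*$.

\begin{Prop}\label{models}
Let $\phi\ge0$ be smooth on $M(F_S)$, and let $\psi_1\ge0$ be smooth and compactly supported on $\RR$. Let $\cE$ range over the models of nonexceptional points.
\begin{enumerate}
\item We have
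\[\limsup_{n\to\infty}e^{-n}\sum_\cE\phi(E)\,\psi_1(\Delta(\cE)-n)\le\frac\fc2\int\phi\,d\tau_S\int\psi_1(t)e^t\,dt .\]
If $\phi$ vanishes on $M^{\rm exc}$, the limit exists and equality holds.
\item Given $\beta>0$, for large $n$, all but $\beta e^n$ of the models with $\psi_1(\Delta-n)\ne0$ have all their fibers in a fixed bounded family.
\item The number of models with $\Delta\le t$ is $\ll e^t$. For $q\le t^4$, the number of these with $\cE_\fp\notin\cU$ is $\ll e^t/q$.
\end{enumerate}
\end{Prop}

\begin{proof}
We first show that models with $\Delta\le2n$ are tame when $m$ is large. Fix $a$ such that $E\omega^a$ is globally generated and has no $H^1$ for all stable $E$. The spaces $H^0(E\omega^a)$ form a vector bundle on $M$, and a fixed ample twist of it is globally generated. Frame the minimal model through the universal bundle. Then $|x|\le C_1n$, and $E\omega^a$ is generated by integral sections of norm at most $e^{C_1n}$, where $C_1$ is independent of $m$ and $N$. By Lemma~\ref{eff}, the quotients of bounded degree have $y\ge y(\cE)-3C_1n$. For a general model, \eqref{langton} shows that the minimal model lies between $Q\cE^{\vee\vee}$ and $\cE^{\vee\vee}$ with $\log|Q|\le2n$. So the same bound holds with a larger $C_1$.

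Now apply Theorem~\ref{mass} with $\psi=\phi(E)\psi_0(\rho)\psi_1(t)\psi_2(z)$. Here $\psi_0$ has compact support in the stable locus and integral one on each $PGL_p(F_S)$-orbit, and $\int\psi_2=r/\zeta^*$. On this support, take the norm defining $\Delta$ from $K_M$. The frames of one model contribute $\phi(E)\psi_1(\Delta-n)$ in total, and $I(\psi)$ is the right side of (1). By Proposition~\ref{wall}(a), the framed models of nonexceptional points that are not semistable have measure $\ll e^{\vartheta'n}$ with $\vartheta'<1$. Letting $\beta\to0$ gives (1). Parts (2) and (3) follow in the same way from Theorem~\ref{mass}, on summing over unit intervals of $\Delta$.
\end{proof}

\subsection{Unstable fibers}

\begin{Lemma}\label{hom}
Let $r=3$, or let $r=5$ and $\deg L\equiv\pm2\pmod5$. On a curve of genus $g$ over an algebraically closed field of characteristic zero, let $G^\pm$ be nonzero bundles of total rank $r$ and total degree $\deg L$. Suppose that all Harder--Narasimhan slopes of $G^+$ exceed $\deg L/r$, and all those of $G^-$ are smaller. Put $k=\rk G^+\rk G^-$, and let $J$ be as in \eqref{langton}. Then $\dim\Hom(G^-,G^+)$ is at most $2J-2$ if $J\ge k$, and at most $2J-1$ if $J<k$.
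\end{Lemma}

\begin{proof}
Let $W$ be a bundle of rank $k\ge2$ and degree $J$ all of whose quotients have positive degree. We claim that
\begin{equation}\label{cliff}
h^0(W)\le\begin{cases}J+k-2&\text{if }J\ge k,\\ k-1+(J-2)^+&\text{if }J<k.\end{cases}
\end{equation}
Let $W_0$ be the saturation of the subsheaf generated by the sections. If $h^0(W)>\rk W_0$, some nonzero section has a zero. Then $W_0$ has a filtration by effective line bundles of degrees $d_i$ with $d_1\ge1$, and $h^0(W)\le\sum\max(d_i,1)$. If $W_0\ne W$, then $\deg W_0\le J-1$, and $h^0(W)\le k-1+(J-2)^+$ follows. If $W_0=W$, then $W$ is an extension of a sheaf of length $J$ by $\cO^k$. So $J\ge k$, for otherwise $\cO$ would split off. In this case $d_k\ge1$ as well, which gives $h^0(W)\le J+k-2$. This proves the claim.

Apply \eqref{cliff} to $\mathcal Hom(G^-,G^+)$. Only the cases with $J<k$ need checking. For $r=3$, the only one is $(k,J)=(2,1)$. For $r=5$, they are $(4,2)$, $(4,3)$, $(6,4)$ and $(6,1)$. All but the last follow from \eqref{cliff}.

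In the last case, after dualizing and twisting, $G^-$ and $G^+$ are stable of degree $1$ and ranks $3$ and $2$. Every nonzero map $f:G^-\to G^+$ is then surjective. Its kernel is $A=\det G^-\otimes(\det G^+)^{-1}$, embedded by $\wedge^2f$, and this embedding determines $f$ up to a scalar. A pencil of maps would give an injective morphism of degree two from $\mathbb P^1$ to $\mathbb P\Hom(A,G^-)$, whose image spans a plane. But $\dim\Hom(A,G^-)\le2$ by \eqref{cliff}.
\end{proof}

We can now prove our second main result.

\begin{Thm}\label{main}
Let $C$ be a smooth projective geometrically connected curve of genus at least two over a number field $F$, and let $\deg L$ be prime to $r\ge2$.
\begin{enumerate}
\item For every continuous $\phi\ge0$ on $M(\mathbb A_F)$,
\[\limsup_{B\to\infty}\frac1B\sum_{\substack{E\in M(F)\setminus M^{\rm exc}\\ H(E)\le B}}\phi(E)\le\frac12\int\phi\,d\tau .\]
\item If $r=3$, or if $r=5$ and $\deg L\equiv\pm2\pmod5$, then \eqref{manin} holds. In particular,
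\[\#\{E\in M(F)\setminus M^{\rm exc}:H(E)\le B\}\sim\tfrac12\,\tau(M(\mathbb A_F))\,B .\]
\end{enumerate}
\end{Thm}

\begin{proof}
We may assume that $\phi\ge0$ is smooth and depends on finitely many places. We may also replace the condition $H\le B$ by a weight $\psi_1(\log H-n)$. For (1), keep only the minimal models in Proposition~\ref{models}(1) and let $S$ grow.

For (2) we need the lower bound. Fix $\beta>0$ and one admissible set $S_0$. A thin set is a finite union of sets, each of which misses a fixed positive proportion of $\cM(\fo/\fp)$ for infinitely many $\fp$ \cite[Section 3.6]{Se}. So its closure in $M(\mathbb A_F)$ has measure zero; compare \cite{BL}. At a cost of $\beta$ in $\int\phi\,d\tau$, we may therefore assume that $\phi$ vanishes on $M^{\rm exc}$ and at the rational points outside $\cU$.

For $S\supset S_0$, the models for $S$ are the models for $S_0$ with stable fibers at the primes of $S\setminus S_0$. We apply Proposition~\ref{models}(1) for $S$, and Proposition~\ref{models}(2), (3) for $S_0$. By (2) of that proposition, at a cost of $\beta e^n$ we may assume that all fibers lie in a bounded family independent of $S$. It then suffices to show that the remaining nonminimal models in the sum number
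\begin{equation}\label{tail}
\ll e^n\sum_{\fp\notin S}q^{-2}+o(e^n),
\end{equation}
with a constant independent of $S$. Indeed, we then let $n\to\infty$, let $S$ grow, and let $\beta\to0$.

Let $\cE_\fp$ be unstable, with $\fp\notin S$. If it has torsion, let $G^+$ be its torsion subsheaf. Then $\dim\Hom(G^-,G^+)=J\le2J-2$. Otherwise, let $G^+$ be the part of its Harder--Narasimhan filtration with slopes above $\deg L/r$. Since the family is bounded, the inequalities of Lemma~\ref{hom} hold for all $\fp\notin S$ once $S$ is large, by constructibility.

The model $\cE$ is determined by $\cE_1$ and the quotient $(\cE_1)_\fp\to G^+$. The Quot scheme has tangent space $\Hom(G^-,G^+)$ at this point, and it varies in a bounded family. So for given $\cE_1$, $\fp$ and $J$, the number of choices is $\ll q^{2J-2}$, unless $G^+$ is a bundle and $J<k$. By \eqref{langton} and Proposition~\ref{models}(3), these cases contribute $\ll e^n/q^2$ for each $\fp$.

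If $J<k$, there are $\ll q^{2J-1}$ choices. But then $\chi(G^-,G^+)=J-k\gamma<0$, so $(\cE_1)_\fp\notin\cU$. For $q\le n^3$, Proposition~\ref{models}(3) again gives $\ll e^n/q^2$. For larger $q$, note that each $\cE_1$ has $\ll n$ fibers outside $\cU$. Indeed, it has $\ll n$ unstable fibers by \eqref{langton}. The other such primes divide the value at $E$ of one of finitely many sections of an ample bundle that cut out $\cM\setminus\cU$, and we may choose a section whose value is nonzero. So the primes with $P\le q<2P$ contribute
\[\ll n\,P^{2J-1}\cdot e^nP^{-2J}=ne^n/P .\]
Summing over dyadic $P\ge n^3$ gives $o(e^n)$. This proves \eqref{tail}.
\end{proof}

The hypothesis on $r$ and $\deg L$ enters only through Lemma~\ref{hom}, whose conclusion fails in general. For example, a stable fiber of rank $4$ and degree $1$ which contains $\cO^3$ has about $q^2$ modifications with $J=1$. To obtain the lower bound in all ranks, one would have to show that such fibers are rare at primes as large as a power of $B$. We have not proved this.

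\end{document}
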